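# A Polynomial Pivot Bound for the Self-Dual Simplex Method with Random and Smoothed Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies Dantzig's self-dual simplex method, which solves a linear program by adding one parameter to both its objective and its right-hand side. The resulting value function is neither convex nor concave, so the counting arguments developed for the shadow-vertex rule do not apply. We lift this function to a convex-concave one, as Li and Cui do for nonconvex recourse, and use the lifting to separate the bases along the path. For an $m\times n$ program drawn from the model that Smale introduced in 1983, the expected number of pivots is $O(\min\{m,n\}^{3/2}\log^{5/2}(m+n))$. Earlier bounds for this method and model were not polynomial. We also prove polynomial smoothed complexity, both for the self-dual method and for Lemke's algorithm on monotone linear complementarity problems.

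**Keywords:** self-dual simplex method, Lemke's algorithm, average-case analysis, smoothed analysis, implicit convexity-concavity

## 1 Introduction

The probabilistic analysis of linear programming seeks to explain why pivoting methods are fast despite their exponential worst cases [5, 22, 23]. One of its first subjects was the self-dual method of Dantzig [10], which is deterministic and needs no feasible starting point. Given $A\in\mathbb R^{m\times n}$, $b\in\mathbb R^m$ and $c\in\mathbb R^n$, the method considers the family

$$
\psi(t)\triangleq\min_x\ \{(c+t\mathbf 1)^\top x \mid Ax+b+t\mathbf 1\ge0,\ x\ge0\},\qquad t\ge0, \tag{1}
$$

where $\mathbf 1$ is the all-ones vector. For large $t$ the origin is optimal. The method lowers $t$ and makes a primal or dual simplex pivot whenever the current basis ceases to be optimal. It stops at $t=0$ with an optimal solution, or earlier with a certificate that none exists. It coincides with Lemke's algorithm [14] applied to the optimality conditions [17].

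We ask whether the expected number of pivots is polynomial in the following two settings:

(i) *Smale's model* [22], in which the data are spherically symmetric or, equivalently, independent standard Gaussians;

(ii) *the smoothed model* [11, 23], in which arbitrary bounded data receive independent Gaussian noise of variance $\sigma^2$.

In setting (i), Smale proved a bound of the form $c(m)(\log n)^{m(m+1)}$, and Megiddo [18] removed the dependence on $n$. Neither bound is polynomial in $m$. Adler and Megiddo [2], Todd [24], and Adler, Karp and Shamir [1] obtained $O(\min\{m,n\}^2)$ for a different algorithm, in which a lexicographic vector $(\epsilon,\epsilon^2,\ldots)$ replaces $\mathbf 1$. That order is tight for the lexicographic variant [2]. The choice of vector matters: for spherically symmetric complementarity problems, the ray associated with $\mathbf 1$ crosses exponentially many cones on average, while the lexicographic ray crosses quadratically many [19]. To our knowledge, the question for Dantzig's original method has remained open.

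Smoothed pivot bounds began with Spielman and Teng [23] and were improved in [9, 12, 25]. The best bound we know is $O(\sigma^{-1/2}n^{11/4}\log^{7/4}m)$, due to Bach and Huiberts [4]. All of these concern algorithms assembled from phases of the shadow-vertex rule. In each phase only the objective moves, so the bases are vertices of a convex polygon. In (1) the objective and the constraints move together. The function $\psi$ is then piecewise quadratic, with curvature of either sign.

Li and Cui [15] meet the same obstacle in two-stage stochastic programs whose first-stage variable enters both the objective and the constraints of the recourse problem. They give the two occurrences separate copies, which makes the value function convex in one copy and concave in the other. This structure, called implicit convexity-concavity, goes back to [8, 16]. We apply their lifting to (1). The slope of $\psi$ is a difference of two partial slopes and can oscillate, but the sum of those slopes is monotone. This sum takes the place of the polygon.

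With $d=\min\{m,n\}$, the expected number of pivots is shown to be

$$
O\big(d^{3/2}\log^{5/2}(m+n)\big)\ \text{ in (i)},\qquad
O\big(\sigma^{-1}d^{7/4}\log^{5/2}((m+n)/\sigma)\big)\ \text{ in (ii)}.
$$

When $m$ and $n$ are polynomially related, the first bound is also below the quadratic cost of the lexicographic variant. The second has a smaller power of the dimension and a larger power of $1/\sigma$ than the bound in [4]. The two smoothed models differ, however, since we impose sign constraints and perturb $c$ as well.

Several other ingredients are borrowed. The plan of showing that a constant fraction of bases have large multipliers and slacks, and then packing such bases, comes from [3, 4], with a precursor in [13]. Identity (4) below is classical in complementarity theory [7]. Lemma 3 is a condition-number estimate in the spirit of [11, 21]. What we add is a packing argument on the diagonal of the lifted function, together with a change of data that creates primal and dual margins at once while staying on that diagonal.

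Section 2 fixes notation and describes the pivot path. Section 3 develops the lifting and its deterministic consequences. Section 4 proves the bounds for linear programs, and Section 5 treats monotone complementarity problems. Section 6 concludes.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix. The indicator vector of a set $B$ is $\mathbf 1_B$. The standard normal distribution function and density are $\Phi$ and $\phi$. The letter $C$ denotes absolute constants that may change between occurrences.

Given $M\in\mathbb R^{N\times N}$ and $q\in\mathbb R^N$, put $w\triangleq Mz+q+t\mathbf 1$ and

$$
\mathcal Q\triangleq\{(z,t)\ge0\mid w\ge0\},\qquad
\mathcal P\triangleq\{(z,t)\in\mathcal Q\mid z^\top w=0\}.
$$

A *vertex* is an extreme point of $\mathcal Q$ that lies in $\mathcal P$. On a nondegenerate instance, each pivot of Lemke's algorithm ends at a new vertex, and only the last vertex can have $t=0$ [7, Section 4.4]. Nondegeneracy holds almost surely when $q$ has a density and is independent of $M$. It therefore suffices to count vertices.

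For problem (1) we have $N=m+n$ and

$$
M=\begin{pmatrix}0&-A^\top\\ A&0\end{pmatrix},\qquad q=(c,b),\qquad z=(x,y),\qquad w=(r,s),
$$

where $r=c+t\mathbf 1-A^\top y$ and $s=b+t\mathbf 1+Ax$. Thus $\mathcal P$ consists of the primal-dual optimal solutions of (1). The self-dual method makes no more pivots than Lemke's algorithm [17].

Throughout, $M$ is monotone, meaning that $z^\top Mz\ge0$ for all $z$. Set $H\triangleq\|q\|_\infty$. On $\mathcal P$ we have $0=z^\top w\ge(t-H)\|z\|_1$, and hence

$$
(z,t)\in\mathcal P,\ z\ne0\quad\Longrightarrow\quad t\le H. \tag{2}
$$

For $B\subseteq\{1,\ldots,N\}$, define

$$
\mathcal S_B\triangleq\{(z,t)\ge0\mid z_i=0\ (i\notin B),\ \ w_i=0\ (i\in B)\}.
$$

This set depends only on $M_{BB}$ and $q_B$.

**Lemma 1.** *Every vertex is an extreme point of $\mathcal S_B$ for $B=\{i\mid w_i=0\}$. If $q$ has a density and is independent of $M$, then almost surely $[M_{BB},\mathbf 1]$ has full row rank whenever $\mathcal S_B\neq\emptyset$. In that case $\mathcal S_B$ lies on a line and has at most two extreme points.*

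*Proof.* The vertex belongs to $\mathcal S_B$ by complementarity. The omitted inequalities $w_i\ge0$, $i\notin B$, are strict there. A sufficiently short segment of $\mathcal S_B$ centered at the vertex would thus lie in $\mathcal Q$, which is impossible.

If the row rank is deficient, then $\mathcal S_B\ne\emptyset$ forces $q_B$ into a proper subspace determined by $M$. This has probability zero. With full row rank, the $|B|$ equations in $|B|+1$ unknowns define a line. ∎

For (1), identify $B$ with a set $I$ of rows and a set $J$ of columns of $A$. Full row rank requires $|I|\le|J|+1$ and $|J|\le|I|+1$. We call pairs $(I,J)$ satisfying these inequalities *admissible*.

## 3 The implicit convexity-concavity of the self-dual value function

All results of this section are deterministic.

### 3.1 The lifted function

Following [15], we separate the two occurrences of the parameter:

$$
\overline\psi(\tau,t)\triangleq\min_x\ \{(c+t\mathbf 1)^\top x\mid Ax+b+\tau\mathbf 1\ge0,\ x\ge0\}.
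$$

Wherever this value is finite, duality gives

$$
\overline\psi(\tau,t)=\max_y\ \{-(b+\tau\mathbf 1)^\top y\mid A^\top y\le c+t\mathbf 1,\ y\ge0\}.
$$

Hence $\overline\psi$ is convex in $\tau$ and concave in $t$, and $\psi(t)=\overline\psi(t,t)$. An off-diagonal value is bounded below by a tangent in the convex variable and above by a tangent in the concave variable. The next lemma computes the gap between these tangents.

**Lemma 2.** *Let $(x,y,t)$ and $(x',y',t')$ belong to $\mathcal P$. Then*

$$
\psi(t)+(t-t')\|y\|_1\ \le\ \overline\psi(t',t)\ \le\ \psi(t')+(t-t')\|x'\|_1. \tag{3}
$$

*The two bounds differ by $r^\top x'+y^\top s'$. Consequently,*

$$
(t-t')\big(\|z'\|_1-\|z\|_1\big)=z^\top w'+z'^\top w. \tag{4}
$$

*Proof.* In the program defining $\overline\psi(t',t)$, the vector $x'$ is primal feasible and $y$ is dual feasible. Their objective values are the right and left sides of (3). The difference is

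$$
(c+t\mathbf 1)^\top x'+y^\top(b+t'\mathbf 1)=(r+A^\top y)^\top x'+y^\top(s'-Ax')=r^\top x'+y^\top s'.
$$

Add the corresponding identity for $\overline\psi(t,t')$. The values $\psi(t)$ and $\psi(t')$ cancel, leaving (4). ∎

### 3.2 Size and packing estimates

Let $\operatorname{val}(A)\triangleq\max\{\min_i(Ax)_i\mid x\ge0,\ \|x\|_1=1\}$ and $v\triangleq|\operatorname{val}(A)|$. Moving one copy of the parameter while the other stays fixed bounds the solutions away from the end of the path.

**Lemma 3.** *Suppose that $v>0$. If $(z,t),(z',t')\in\mathcal P$ and $t'<t\le H$, then*

$$
\|z\|_1\le\frac{2H}{v}+\frac{8H^2}{v\,(t-t')}.
$$

*Proof.* Suppose first that $\operatorname{val}(A)=-v$. Every $x\ge0$ then has $(Ax)_i\le-v\|x\|_1$ for some $i$. Primal feasibility gives $\|x\|_1,\|x'\|_1\le2H/v$. By (3),

$$
(t-t')\|y\|_1\le\overline\psi(t',t)-\psi(t)\le(c+t\mathbf 1)^\top(x'-x)\le8H^2/v.
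$$

If $\operatorname{val}(A)=v$, every $y\ge0$ has $(A^\top y)_j\ge v\|y\|_1$ for some $j$. Dual feasibility gives $\|y\|_1,\|y'\|_1\le2H/v$. Exchanging the two points in (3) yields

$$
(t-t')\|x\|_1\le\psi(t)-\overline\psi(t,t')\le(b+t\mathbf 1)^\top(y'-y)\le8H^2/v.\qquad∎
$$

A lower bound on the right side of (4) limits the number of points in the following way.

**Lemma 4.** *Let $t_1,\ldots,t_K$ lie in an interval of length $h$, and let $Z_1,\ldots,Z_K\in[1,\rho]$. Suppose that, for some $\kappa>0$,*

$$
(t_i-t_j)(Z_j-Z_i)\ge\kappa\min\{Z_i,Z_j\}\qquad\text{for all }i\ne j.
$$

*Then $K\le1+\log_2\rho+\sqrt{2h\log\rho/\kappa}$.*

*Proof.* Order the points so that $t_i$ decreases. Then $Z_i$ increases. At most $\log_2\rho$ indices satisfy $Z_{i+1}\ge2Z_i$. For each remaining index, the inequality $u-1\le2\log u$ on $[1,2]$ gives

$$
(t_i-t_{i+1})\log(Z_{i+1}/Z_i)\ge\kappa/2.
$$

Take square roots and sum. By the Cauchy–Schwarz inequality, the resulting left side is at most $\sqrt{h\log\rho}$. ∎

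## 4 The self-dual method and its expected number of pivots

### 4.1 The probabilistic framework

Multiplying $(A,b,c)$ by a positive number only rescales $t$. We may therefore normalize the noise.

> **Assumption A.** The entries of $A$, $b$ and $c$ are independent Gaussian variables with variance $1$ and means in $[-\mu,\mu]$.

Smale's model is the case $\mu=0$, and the smoothed model is the case $\mu=1/\sigma$. We use the parameters

$$
k\triangleq\min\{m,n\}+1,\qquad \lambda\triangleq\log(N+1),\qquad \ell\triangleq\lambda+\log(1+\mu),\qquad L\triangleq2k\lambda,\qquad \Lambda\triangleq\sqrt{2\lambda},
$$

$$
\delta\triangleq\frac1{32L\Lambda},\qquad
\varepsilon\triangleq\frac{\delta}{4k(\Lambda+\sqrt k\,\mu)},\qquad
R\triangleq(1+\mu)e^{6L}.
$$

An admissible pair has $|I|,|J|\le k$, so there are at most $e^L$ such pairs. The size of a point $(x,y,t)$ is measured by

$$
X\triangleq\sqrt k+\|x\|_1,\qquad Y\triangleq\sqrt k+\|y\|_1,\qquad Z\triangleq X+Y.
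$$

**Definition 1.** An admissible pair $(I,J)$ is *robust* if some point of $\mathcal P$ satisfies $Z\le2R$ and

$$
x_j\ge\frac{\varepsilon X}{2}\ \ (j\in J),\qquad
y_i\ge\frac{\varepsilon Y}{2}\ \ (i\in I),\qquad
s_i\ge\frac{\delta X}{\sqrt{2k}}\ \ (i\notin I),\qquad
r_j\ge\frac{\delta Y}{\sqrt{2k}}\ \ (j\notin J).
$$

The estimates of Section 3 show that robust pairs are few.

**Proposition 1.** *Under Assumption A, the number $K$ of robust pairs satisfies*

$$
\mathbb E[K]\le C\,k^{3/2}(1+\mu)^{1/2}(1+\sqrt k\,\mu)^{1/2}\,\ell^{5/2}.
$$

*Proof.* Discard $(\emptyset,\emptyset)$ and choose one point as in Definition 1 for each remaining robust pair. By (2), the chosen points have $t\in[0,H]$.

Two distinct pairs disagree on some row or column. That index contributes at least

$$
\frac{\varepsilon\delta}{2\sqrt{2k}}\min\{XY',X'Y\}
$$

to the right side of (4), all of whose terms are nonnegative. Divide the points into two classes according to whether $X\ge Y$. Within either class, $\min\{XY',X'Y\}\ge\frac{\sqrt k}{2}\min\{Z,Z'\}$. Each class therefore satisfies the hypothesis of Lemma 4 with

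$$
\kappa\triangleq\varepsilon\delta/6,\qquad 1/\kappa\le Ck^3\lambda^{7/2}(1+\sqrt k\,\mu). \tag{5}
$$

To control $v$, write $A=A_0+\xi\mathbf 1\mathbf 1^\top$, where $\xi$ is the average of the noise entries of $A$. Then $\xi$ is Gaussian with variance $1/(mn)$ and is independent of $A_0$. Since $\operatorname{val}(A)=\operatorname{val}(A_0)+\xi$,

$$
\mathbb P(v\le a)\le a\sqrt{mn}\qquad\text{for all }a>0. \tag{6}
$$

Let $t_0$ be the smallest parameter among the chosen points. By Lemma 3, the points with $t\ge t_0+1/L$ satisfy

$$
Z\le\rho\triangleq2\sqrt k+(2H+8LH^2)/v.
$$

The other points have parameters in an interval of length $1/L$ and satisfy $Z\le2R$. Applying Lemma 4 to both groups in each class gives

$$
K\le C\left(\log(2R)+\sqrt{\frac{\log(2R)}{L\kappa}}+\sqrt{\frac{H\log\rho}{\kappa}}\right).
$$

We have $\log(2R)\le Ck\ell$ and $\log(2R)/L\le C\ell$. The usual bound on Gaussian maxima gives $\mathbb E[H]\le C\sqrt\lambda\,(1+\mu)$. Jensen's inequality and (6) give $\mathbb E[\log\rho]\le C\ell$. Finally,

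$$
\mathbb E\big[\sqrt{H\log\rho}\,\big]\le\sqrt{\mathbb E[H]\,\mathbb E[\log\rho]}.
$$

Substituting these estimates and (5) proves the claim. ∎

### 4.2 Pivot analysis

It remains to compare vertices with robust pairs. The first lemma controls the cost of tightening many independent Gaussian inequalities. It plays the role of the slack estimate in [4].

**Lemma 5.** *Let $(u_i)$ be a family of at most $N$ real numbers with $\prod_i\Phi(u_i)\ge e^{-L}$. If $u_i'\ge\min\{u_i,\Lambda\}-2\delta$ for every $i$, then*

$$
\prod_i\Phi(u_i')\ge e^{-2}\prod_i\Phi(u_i).
$$

*Proof.* Put $f\triangleq-\log\Phi$. We use the standard bounds

$$
\frac{\phi(u)}{1+u}\le1-\Phi(u)\le\tfrac12e^{-u^2/2}\qquad(u\ge0).
$$

For $u\ge0$ they give $|f'(u)|\le2\phi(u)\le2(1+u)f(u)$. For $u<0$ they give

$$
|f'(u)|\le1+|u|\le2\log2+u^2\le2f(u).
$$

Thus $|f'|\le4\Lambda f$ on $(-\infty,\Lambda]$. On that interval it follows that

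$$
f(u-2\delta)\le e^{8\Lambda\delta}f(u)\le\Big(1+\frac1{2L}\Big)f(u).
$$

Also $f(\Lambda)\le1/N$. With $G\triangleq\sum_if(u_i)\le L$, we conclude that

$$
\sum_if(u_i')\le\Big(1+\frac1{2L}\Big)(G+1)\le G+2.\qquad∎
$$

We next construct the change of data. Fix an admissible pair $(I,J)$. Let $D\triangleq(A_{IJ},b_I,c_J)$, with mean $\overline D$ and density $\gamma$. Write $\mathcal S(D)$ for the corresponding set $\mathcal S_B$, and put

$$
\theta\triangleq\varepsilon\max\{|I|,|J|\},\qquad \alpha\triangleq\theta/|J|,\qquad \beta\triangleq\theta/|I|.
$$

Terms involving an empty index set are omitted throughout. Admissibility gives $\alpha,\beta\in[\varepsilon,2\varepsilon]$ and $\theta\le\varepsilon k$.

Let $E_I$ and $E_J$ be the orthogonal projectors onto the all-ones directions of $\mathbb R^I$ and $\mathbb R^J$. Set $P_I\triangleq\mathrm{Id}+\theta E_I$ and $P_J\triangleq\mathrm{Id}+\theta E_J$. Define the invertible linear map $TD\triangleq(\tilde A,\tilde b,\tilde c)$ by

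$$
\tilde A=P_I^{-1}A_{IJ}P_J^{-1},\qquad
\tilde b=P_I^{-1}b_I-\alpha\sqrt k\,\tilde A\mathbf 1,\qquad
\tilde c=P_J^{-1}c_J+\beta\sqrt k\,\tilde A^\top\mathbf 1.
$$

To a point $p=(x,y,t)\in\mathcal S(D)$ we associate $\tilde p=(\tilde x,\tilde y,\tilde t)$, where

$$
\tilde x=x+\alpha X\mathbf 1_J,\qquad \tilde y=y+\beta Y\mathbf 1_I,\qquad \tilde t=t/(1+\theta). \tag{7}
$$

Both copies of the parameter are divided by the same factor. This keeps the new point on the diagonal of the lifted problem.

**Lemma 6.** *Under Assumption A, the following hold.*

*(a) If $p\in\mathcal S(D)$, then $\tilde p\in\mathcal S(TD)$.*

*(b) There is a set $\mathcal G$ with $\mathbb P(D\notin\mathcal G)\le e^{-L}$ on which $|\det T|\,\gamma(TD)\ge e^{-2}\gamma(D)$.*

*Proof.* (a) We have $\tilde x_J=P_Jx_J+\alpha\sqrt k\,\mathbf 1$ and $\tilde y_I=P_Iy_I+\beta\sqrt k\,\mathbf 1$. Therefore

$$
\tilde A\tilde x_J+\tilde b=P_I^{-1}(A_{IJ}x_J+b_I)=-\tilde t\,\mathbf 1,\qquad
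\tilde c-\tilde A^\top\tilde y_I=P_J^{-1}(c_J-A_{IJ}^\top y_I)=-\tilde t\,\mathbf 1.
$$

(b) Consider the subspace of data whose matrix part has the form $a\mathbf 1^\top+\mathbf 1a'^\top$ and whose vector parts are arbitrary. Its dimension is at most $4k\le2L$. Let $\Pi$ be the orthogonal projector onto it, and set

$$
\mathcal G\triangleq\{D\mid\|\Pi(D-\overline D)\|\le3\sqrt L\}.
$$

Gaussian concentration gives $\mathbb P(D\notin\mathcal G)\le e^{-L}$.

Since $P_I^{-1}=\mathrm{Id}-\frac\theta{1+\theta}E_I$, and likewise for $J$, the increment $\Delta\triangleq TD-D$ lies in this subspace. Moreover,

$$
\|E_IA_{IJ}\|,\ \|A_{IJ}E_J\|\le\|\Pi D\|,\qquad
\|\tilde A\mathbf 1\|,\ \|\tilde A^\top\mathbf 1\|\le\sqrt k\,\|\Pi D\|.
$$

Each of the three parts of $\Delta$ thus has norm at most $3\varepsilon k\|\Pi D\|$. On $\mathcal G$ we have

$$
\|\Pi D\|\le3\sqrt L+(k+1)\mu\le3\sqrt L\,(1+\sqrt k\,\mu),
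$$

so $\|\Delta\|\le\frac{27}4\delta\sqrt L\le1/(4\sqrt L)$. Hence

$$
\log\frac{\gamma(TD)}{\gamma(D)}=-\langle\Pi(D-\overline D),\Delta\rangle-\tfrac12\|\Delta\|^2\ge-1.
$$

The map $T$ is block triangular, and $|\det T|\ge(1+\theta)^{-(2k+2)}\ge e^{-1}$. ∎

**Proposition 2.** *Under Assumption A, the number $V$ of vertices satisfies $\mathbb E[V]\le2e^4\,\mathbb E[K]+8$.*

*Proof.* We first dispose of the vertices with $Z>R$.

Each row of the inverse of a square matrix has norm equal to the reciprocal of the distance from the corresponding column to the span of the others. For a square submatrix of $A$, that distance is at most $a$ with probability at most $a$. A union bound shows that, outside an event of probability $e^{-L}$, all entries of all such inverses have absolute value at most $e^{3L}$. Outside a further event of probability $e^{-L}$, we have $H\le\mu+2\sqrt L$.

At a vertex, $x$ and $y$ are extreme points of the primal and dual feasible sets for the given $t$. Their nonzero coordinates are therefore obtained by inverting square submatrices of $A$. Outside the two exceptional events, (2) gives

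$$
Z\le2\sqrt k+4k^2He^{3L}\le R.
$$

Lemma 1 gives $V\le2e^L$ almost surely. The expected number of vertices with $Z>R$ is thus at most $4$.

Now fix an admissible pair. Let $p(D)$ be the lexicographically first extreme point of $\mathcal S(D)$; the same argument will apply to the last one. Restrict attention to data $D$ for which $p(D)$ exists and has $Z\le R$.

Conditionally on $D$, the slacks $s_i$ for $i\notin I$ and $r_j$ for $j\notin J$ at $p(D)$ are independent Gaussians. Indeed, they involve disjoint sets of entries, none of which belongs to $D$. Let $(u_i)$ list the ratios of mean to standard deviation of all these slacks. Then

$$
g(D)\triangleq\mathbb P\big(p(D)\in\mathcal P\mid D\big)=\prod_i\Phi(u_i).
$$

Define $(\tilde u_i)$ in the same way at the point $\tilde p$ of (7). We claim that

$$
\tilde u_i\ge\min\{u_i,\Lambda\}-\delta. \tag{8}
$$

Consider a row slack; column slacks are symmetric. Its standard deviation at $p$ is $\nu=\sqrt{1+\|x\|^2}$. Its mean is $t+a(x)$, where $a$ is affine with coefficients in $[-\mu,\mu]$. Since $|J|\le k$,

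$$
X\le\sqrt{2k}\,\nu,\qquad |a(x)|\le\mu X,\qquad |a(\tilde x)-a(x)|\le\theta\mu X.
$$

The mean and standard deviation at $\tilde p$ therefore satisfy

$$
\tilde t+a(\tilde x)\ge\frac{t+a(x)}{1+\theta}-2\theta\mu X,\qquad
\nu\le\tilde\nu\le\nu+2\varepsilon\sqrt k\,X\le(1+3\varepsilon k)\nu.
$$

Put $\omega\triangleq\nu/((1+\theta)\tilde\nu)$, so that $1-4\varepsilon k\le\omega\le1$. Then

$$
\tilde u_i\ge\omega u_i-3\varepsilon k^{3/2}\mu\ge\min\{u_i,\Lambda\}-4\varepsilon k(\Lambda+\sqrt k\,\mu),
$$

which is (8).

Suppose now that the data indexed by $(I,J)$ equal $TD$. With conditional probability $\prod_i\Phi(\tilde u_i-\delta)$, each remaining slack at $\tilde p$ is at least $\delta$ times its standard deviation. In that event $\tilde p\in\mathcal P$ by Lemma 6(a). Furthermore, $\tilde X\le2X$ and $\tilde X\le\sqrt{2k}\,\tilde\nu$, and the analogous bounds hold for $\tilde Y$. Together with (7), these show that $\tilde p$ meets every requirement of Definition 1.

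Let $\mathcal D$ consist of the data under consideration that lie in $\mathcal G$ and have $g(D)\ge e^{-L}$. Integrating over $T\mathcal D$ and using Lemmas 5 and 6(b), we obtain

$$
\mathbb P\big((I,J)\text{ is robust}\big)
\ge\int_{\mathcal D}e^{-2}g(D)\,|\det T|\,\gamma(TD)\,dD
\ge e^{-4}\int_{\mathcal D}g(D)\gamma(D)\,dD.
$$

Each of the two restrictions defining $\mathcal D$ removes at most $e^{-L}$ from the last integral. Hence

$$
\mathbb P\big(p(D)\text{ exists, lies in }\mathcal P\text{ and has }Z\le R\big)
\le e^4\,\mathbb P\big((I,J)\text{ is robust}\big)+2e^{-L}.
$$

Sum over both extreme points and all admissible pairs. By Lemma 1, the expected number of vertices with $Z\le R$ is at most $2e^4\,\mathbb E[K]+4$. ∎

Propositions 1 and 2 together prove the main result.

**Theorem 1 (Expected number of pivots of the self-dual method).** *Under Assumption A, the expected number of pivots of Dantzig's self-dual method, and of Lemke's algorithm applied to (1), is at most*

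$$
C\,\min\{m,n\}^{3/2}\,(1+\mu)^{1/2}\Big(1+\mu\sqrt{\min\{m,n\}}\Big)^{1/2}\log^{5/2}\!\big((m+n)(1+\mu)\big).
$$

The theorem assumes neither feasibility nor boundedness of the linear program. Taking $\mu=0$ and $\mu=1/\sigma$ answers the two questions of Section 1.

**Corollary 1 (Average-case and smoothed complexity).** *Let $d=\min\{m,n\}$.*

*(a) In Smale's model, the self-dual method makes $O(d^{3/2}\log^{5/2}(m+n))$ pivots in expectation.*

*(b) If data with entries in $[-1,1]$ receive independent $\mathcal N(0,\sigma^2)$ noise, where $0<\sigma\le1$, it makes $O(\sigma^{-1}d^{7/4}\log^{5/2}((m+n)/\sigma))$ pivots in expectation.*

## 5 An extension to monotone complementarity problems

Identity (4) survives as an inequality for every monotone matrix. Indeed, expanding $(z-z')^\top(w-w')$ at two points of $\mathcal P$ gives

$$
(t-t')\big(\|z'\|_1-\|z\|_1\big)\ge z^\top w'+z'^\top w. \tag{9}
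$$

Lemke's algorithm can take exponentially many pivots on this class [20]. We show that it takes polynomially many in expectation under a perturbation that preserves monotonicity.

> **Assumption B.** $M=\overline M+W$ and $q=\overline q+g$, where $\overline M$ is monotone and the entries of $\overline M$ and $\overline q$ lie in $[-\mu,\mu]$. The matrix $W$ is skew-symmetric. Its entries above the diagonal and the entries of $g$ are independent standard Gaussians.

**Theorem 2 (Smoothed complexity of Lemke's algorithm).** *Under Assumption B, the expected number of pivots of Lemke's algorithm with covering vector $\mathbf 1$ is at most*

$$
C\,N^{11/4}(1+\mu)\log\big((N+1)(1+\mu)\big).
$$

*Proof.* The symbols $R$, $\varepsilon$, $\delta$ and $Z$, and the term robust, are redefined within this proof.

We begin with a crude bound on the vertices. Almost surely, a vertex with $t>0$ has exactly one index $i$ with $z_i=w_i=0$. With $B=\{j\mid w_j=0\}$, the vertex solves a square system with matrix $[M_{B,B\setminus i},\mathbf 1]$ and right side $-q_B$.

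The determinant $f$ of this matrix is a polynomial in $W$. Its part of degree $|B|-1$ is $\det[W_{B,B\setminus i},\mathbf 1]$, and this part is not identically zero. To see this, order $B$ with $i$ last, and take $W_{BB}$ tridiagonal with superdiagonal entries $1$. The columns of $W_{B,B\setminus i}$ are then independent and orthogonal to $(1,0,1,0,\ldots)$, whereas $\mathbf 1$ is not orthogonal to that vector. The leading coefficients of $f$ are integers, so its Hermite expansion gives $\mathbb E[f^2]\ge1$.

The Carbery–Wright inequality [6] states that a nonzero polynomial of degree at most $N$ in independent standard Gaussians satisfies

$$
\mathbb P\big(|f|\le a\,\mathbb E[f^2]^{1/2}\big)\le CNa^{1/N}.
$$

Take $a=(N^24^N)^{-N}$ and apply a union bound over $(B,i)$. Together with Gaussian concentration, this shows that, outside an event of probability $C2^{-N}$, all these determinants have absolute value at least $a$ and

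$$
\|W\|\le CN,\qquad \|g\|\le C\sqrt N. \tag{10}
$$

By Cramer's rule and Hadamard's inequality, every vertex with $t>0$ then has $\|z\|_1\le R$, where $\log R=C(N^2+N\log(1+\mu))$.

Let $\mathcal E_B$ be the event that $\mathcal P\cap\mathcal S_B$ contains a point with $\|z\|_1\le R$. By Lemma 1, the expected number of pivots is at most $C+2\sum_B\mathbb P(\mathcal E_B)$.

Put $\varepsilon\triangleq N^{-2}/(1+\mu)$, $\delta\triangleq N^{-3/2}$ and $Z\triangleq1+\|z\|_1$. Call $B$ robust if some point of $\mathcal P$ satisfies

$$
Z\le R+2,\qquad z_i\ge\varepsilon\ \ (i\in B),\qquad w_i\ge\delta Z\ \ (i\notin B).
$$

Consider the volume-preserving affine change of data

$$
\tilde W=W+\delta\big(\mathbf 1_{B^c}\mathbf 1_B^\top-\mathbf 1_B\mathbf 1_{B^c}^\top\big),\qquad
\tilde q=q-\varepsilon M\mathbf 1_B+\delta\mathbf 1_{B^c}.
$$

If $(z,t)$ witnesses $\mathcal E_B$, set $\tilde z=z+\varepsilon\mathbf 1_B$. In the new instance, the point $(\tilde z,t)$ has slack

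$$
\tilde w=w+\delta(1+\|\tilde z\|_1)\mathbf 1_{B^c}.
$$

Thus $B$ is robust for the new data.

Outside an event of probability $C2^{-N}$, both (10) and $|\mathbf 1_{B^c}^\top W\mathbf 1_B|\le CN^{3/2}$ hold. In that case $\|\tilde q-q\|\le C/\sqrt N$, and the logarithm of the Gaussian density changes by at most $C$. Therefore

$$
\mathbb P(\mathcal E_B)\le C\,\mathbb P(B\text{ is robust})+C2^{-N}.
$$

By (2) and (9), Lemma 4 applies to the nonempty robust sets with $\kappa=\varepsilon\delta$, $h=H$ and $\rho=R+2$. Their number is at most

$$
C\log R+C\sqrt{H\,N^{7/2}(1+\mu)\log R}.
$$

Taking expectations and using $\mathbb E[H]\le C(1+\mu)\sqrt{\log(N+1)}$ finishes the proof. ∎

## 6 Conclusion

The self-dual method follows the diagonal of a convex-concave value function. The two partial slopes of that function supply the monotone quantity needed to count its bases. This gives polynomial bounds for Dantzig's unmodified method in both Smale's model and the smoothed model, and a polynomial smoothed bound for Lemke's algorithm on monotone problems.

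We have not proved matching lower bounds. It remains open whether the exponent $3/2$ in Corollary 1(a) is sharp, whether $\sigma^{-1}$ can be improved to $\sigma^{-1/2}$, and whether the bounds persist when the objective is left unperturbed.
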